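\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\cO{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\title[Inverse problem for anisotropic elastic waves]{An inverse boundary value problem for anisotropic elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether the density and the twenty-one stiffness coefficients of a smooth three-dimensional elastic body are determined by dynamic measurements of displacement and traction on its boundary. The Taylor series of the coefficients on the measured part of the boundary is assumed known. We prove uniqueness in every region swept out by pseudoconvex surfaces, under an algebraic condition that holds for a generic stiffness tensor. These assumptions concern only one of the two media being compared. We also prove uniqueness in a neighborhood of almost every homogeneous medium, with no convexity assumption. The proofs use forward and backward waves whose phases solve the eikonal equation of the fastest mode.
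\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded domain with a smooth boundary. A \emph{medium} is a pair $m=(c,\rho)$ of smooth real functions on $\overline\Omega$, where $\rho>0$ and the tensor $c$ satisfies
$$c_{ijkl}=c_{jikl}=c_{klij},\qquad c_{ijkl}A_{ij}A_{kl}>0\quad\text{for real symmetric } A\neq0 .$$
Repeated indices are summed, and we write $c[A]_{ij}=c_{ijkl}A_{kl}$. Small vibrations of the body are described by
\begin{equation}\label{wave}
\begin{cases}
Pu:=\rho\,\p_t^2u-\dv c[\nabla u]=0&\text{on }\R\times\Omega,\\
u=f&\text{on }\R\times\p\Omega,\\
u=0&\text{for }t\ll0.
\end{cases}
\end{equation}
Physically, $u$ is the displacement, $\rho$ is the density and $c$ is the stiffness tensor, which converts strain into stress. In the absence of material symmetries, $c$ has twenty-one independent components. Given an open set $\Sigma\subset\p\Omega$, the Dirichlet-to-Neumann map
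$$\Lambda^\Sigma_m f=c[\nabla u]\nu\,\big|_{\R\times\Sigma},\qquad f\in C_c^\infty(\R\times\Sigma;\R^3),$$
sends a boundary displacement to the resulting traction. Here $\nu$ is the outer unit normal. We study the following question.
\begin{center}
\fbox{(IP)\quad\emph{Does $\Lambda_m^\Sigma$ determine $c$ and $\rho$?}}
\end{center}
This is the basic identifiability question for seismic and ultrasonic imaging of anisotropic materials.

\subsection{Previous literature}
For the scalar wave equation, the analogous problem is solved by the boundary control method \cite{BK92}. That method relies on the presence of a single wave speed. For isotropic elasticity, Rachele recovered the wave speeds and the density under geometric assumptions \cite{Ra1,Ra2}. Results under a convex foliation condition are due to Stefanov, Uhlmann and Vasy \cite{SUV} and to Bhattacharyya \cite{Bh}. A solution of the static isotropic problem was recently announced in \cite{OAI}.

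The known anisotropic results restrict either the symmetry of $c$ or its dependence on position. Some parameters of transversely isotropic media are recovered in \cite{MR,dHUV}, piecewise constant media are treated in \cite{CNO}, and piecewise analytic media with symmetries in \cite{dHNZ}. Possible gauge freedoms are discussed in \cite{IS}. The fastest waves follow the geodesics of a Finsler metric, which can be recovered from the travel times of \emph{interior} sources \cite{dHILS}. De Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{dHILV} showed that a small piece of a slowness surface determines a generic stiffness tensor. These facts do not answer (IP), because travel times between boundary points do not determine a Finsler metric, see e.g.\ \cite{Iv}. We know of no earlier uniqueness theorem for smooth media with general anisotropy, even near a constant medium.

\subsection{Main result}
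For $\eta,\xi\in\C^3$ we define the matrices
$$c(\eta,\xi)_{ik}=c_{ijkl}\eta_j\xi_l,\qquad \Gamma(\xi)=c(\xi,\xi),\qquad \Gamma'(\xi;\eta)=c(\eta,\xi)+c(\xi,\eta).$$
Their dependence on $x$ is often suppressed. The \emph{slowness polynomial} is
$$p(x,\omega,\xi)=\det\big(\Gamma(x,\xi)-\rho(x)\omega^2I\big).$$
Given a smooth real function $\psi(x)$, write $p(x,\omega,\xi+i\tau\nabla\psi)=p_1+i\tau p_2$, where $p_1,p_2$ are real polynomials in $(\omega,\xi,\tau)$, and set
$$b_\psi=\{p_1,p_2\}=\p_\xi p_1\cdot\p_xp_2-\p_xp_1\cdot\p_\xi p_2 .$$

\begin{hypothesis}\label{hypo}
The following conditions hold at the point $x$.
\begin{itemize}
\item[(H1)] The polynomial $p(x,\cdot,\cdot)$ is irreducible over $\C$, and there is no real $\xi\ne0$ for which $\Gamma(x,\xi)$ is a multiple of the identity.
\item[(H2)] $N=\nabla\psi(x)\neq0$. Moreover, let $(\omega,\xi,\tau)\ne0$ be real with $\tau\geq0$, and suppose that $p=N\cdot\p_\xi p=0$ at $(x,\omega,\xi+i\tau N)$. Then either
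\begin{itemize}
\item[(a)] $b_\psi(x,\omega,\xi,\tau)>0$, or
\item[(b)] $\tau=0$ and $\Gamma'(\xi;N)$ is definite on the kernel of $\Gamma(\xi)-\rho\omega^2I$.
\end{itemize}
\end{itemize}
\end{hypothesis}

Alternative (a) is H\"ormander's strong pseudoconvexity condition \cite[Chapter 28]{Ho}. For $\tau=0$, it says that rays tangent to a level set of $\psi$ bend towards larger values of $\psi$. Alternative (b) allows acoustic axes, that is, directions in which two speeds coincide. It asks that the rays belonging to such an axis all cross the level set in the same direction.

To give examples, let us call $N\neq0$ \emph{admissible} at $x$ if (b) holds whenever $p=0$ and $\p_\xi p=0$ at $(x,\omega,\xi+i\tau N)$, with $(\omega,\xi,\tau)$ as in (H2). We show in Proposition~\ref{prop_ex} that (H1) holds outside a proper algebraic set of tensors, and that generic weakly anisotropic tensors have admissible directions. We also show that (H2) holds whenever $\nabla\psi(x)$ is admissible and $\psi$ is sufficiently convex at $x$.

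\begin{theorem}\label{thm_main}
Let $m_1,m_2$ be media on $\overline\Omega$ with the same Taylor series at every point of $\Sigma$. Let $\psi\in C^\infty(\R^3)$ satisfy $\p\Omega\cap\{\psi\geq0\}\subset\Sigma$, and suppose that $m_1$ and $\psi$ satisfy Hypothesis~\ref{hypo} on $\overline\Omega\cap\{\psi>0\}$. If $\Lambda^\Sigma_{m_1}=\Lambda^\Sigma_{m_2}$, then
$$c_1=c_2\quad\text{and}\quad\rho_1=\rho_2\qquad\text{on }\Omega\cap\{\psi>0\}.$$
\end{theorem}

No condition is imposed on $m_2$ in the interior, and the conclusion involves no gauge.

\subsection{Results near homogeneous media and open cases}
Theorem~\ref{thm_main} and Proposition~\ref{prop_ex}(iv) give the following.

\begin{corollary}\label{cor}
Let $m_0$ be a constant medium that satisfies (H1) and has an admissible direction. Every medium sufficiently close to $m_0$ in $C^1(\overline\Omega)$ is determined, among all media, by its Taylor series on $\p\Omega$ and its Dirichlet-to-Neumann map on $\p\Omega$.
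\end{corollary}

When both media are nearly constant, the acoustic axes need no attention. The next theorem applies to almost every constant medium, however strong its anisotropy.

\begin{theorem}\label{thm_hom}
Let $m_0$ be a constant medium that satisfies (H1). There are $k_0\in\mathbb N$ and $\varepsilon>0$ with the following property. If $m_1,m_2$ lie within distance $\varepsilon$ of $m_0$ in $C^{k_0}(\overline\Omega)$, have the same Taylor series on $\p\Omega$, and satisfy $\Lambda_{m_1}^{\p\Omega}=\Lambda_{m_2}^{\p\Omega}$, then $m_1=m_2$.
\end{theorem}

We do not resolve (IP) in full generality. The boundary Taylor series is assumed rather than recovered, and we prove nothing for large perturbations that violate (H2). Isotropic and transversely isotropic tensors have reducible slowness polynomials, so they are excluded by (H1).

\subsection{Outline of key ideas}
A related argument appears in Feizmohammadi's work on the heat equation with unknown principal coefficients \cite{Fei}. There, growing and decaying solutions are built from a real phase that solves an eikonal equation. An ordinary energy estimate with the corresponding exponential weight controls the remainders, whatever the geometry. The phases of the two media are unknown, but they must agree at the boundary, since otherwise one exponential would dominate the other. A boundary rigidity theorem then completes the proof.

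The first two steps have analogues in elasticity. The weighted energy estimate holds for arbitrary anisotropy, provided that the phase belongs to the fastest mode (Proposition~\ref{prop_energy}). We work in the time domain, with waves supported after or before a front $t=\phi(x)$. Comparing arrival times shows that the two unknown phases agree in the region already determined.

Boundary rigidity is not available in our setting. Adding the forward and backward waves gives a regular solution whose Taylor coefficients on the front are the WKB amplitudes. A Carleman estimate then shows that the differences of the phases and amplitudes are small relative to $m_1-m_2$. The joining of two waves along a common front goes back to Rakesh and Salo \cite{RS}, who adapted the Bukhgeim--Klibanov method \cite{BuK,IY} to recover a scalar potential. The closest works on unknown principal coefficients of scalar wave equations are those of Oksanen, Rakesh and Salo \cite{ORS1,ORS2}, which use distorted plane waves.

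The main new point is algebraic. The first two amplitude equations of the fastest mode form an overdetermined elliptic system for all twenty-two components of $m_1-m_2$ (Lemma~\ref{lem_alg}). As in \cite{dHILV}, irreducibility passes information from the fastest mode to the other two. The symmetry of the stress then excludes changes of coordinates, which do obstruct uniqueness for scalar equations.

\section{Reformulation of the inverse problem}

Let $\cO$ be a bounded smooth domain and let $m_1,m_2$ be media on $\overline\cO$, with operators $P_1,P_2$. We denote by $E_j^\pm f$ the solution of $P_ju=f$ that vanishes on $\R\times\p\cO$ and for $\pm t\ll0$. The operator $E_j^-$ is the transpose of $E_j^+$. It is also obtained from $E_j^+$ by reversing time.

\begin{definition}
An open set $U\subset\cO$ is \emph{matched} if $m_1=m_2$ on $U$ and $E_1^\pm f=E_2^\pm f$ on $\R\times U$ for all $f\in C_c^\infty(\R\times U)$.
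\end{definition}

By continuity, the identity then holds for all $f\in L^2$ with compact support in $\R\times U$.

\begin{lemma}\label{lem_glue}
Suppose that $\Omega\subset\cO$, that the closure of $\p\Omega\cap\cO$ lies in $\Sigma$, and that $m_1=m_2$ on $\cO\setminus\Omega$. If $\Lambda^\Sigma_{m_1}=\Lambda^\Sigma_{m_2}$, then $U_0=\cO\setminus\overline\Omega$ is matched.
\end{lemma}

\begin{proof}
Let $u=E_1^+f$ with $f\in C_c^\infty(\R\times U_0)$. The trace of $u$ on $\R\times\p\Omega$ is supported over a compact subset of $\Sigma$. Let $\tilde u$ solve \eqref{wave} for $m_2$ with this boundary value. By causality and the assumption, $u$ and $\tilde u$ have the same traction on $\R\times\Sigma$. Hence the function equal to $\tilde u$ in $\Omega$ and to $u$ in $U_0$ is $E_2^+f$. Time reversal gives the claim for $E_j^-$.
\end{proof}

The following local statement is proved in Section~\ref{sec_local}.

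\begin{proposition}\label{prop_local}
Let $m_1$ and $\psi$ satisfy Hypothesis~\ref{hypo} at $x_0\in\cO$. Suppose that a matched set $U$ contains all points near $x_0$ at which $\psi>\psi(x_0)$. Then $m_1=m_2$ near $x_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_main} via Proposition~\ref{prop_local}]
Push $\p\Omega$ slightly outwards inside $\Sigma$ to obtain a domain $\cO\supset\overline\Omega\cap\{\psi\geq0\}$ as in Lemma~\ref{lem_glue}. Extend $m_1$ smoothly and set $m_2=m_1$ on $\overline\cO\setminus\overline\Omega$. Suppose, for a contradiction, that the maximum $s$ of $\psi$ on $\supp(m_1-m_2)$ is positive, and let $x_0$ be a point where it is attained. The media agree on $U=U_0\cup(\cO\cap\{\psi>s\})$.

Let $w$ be smooth, with $P_1w=0$ on $\R\times U$ and $w=0$ on $\R\times U_0$. We claim that $w=0$ on $\R\times U$. Otherwise, $\psi$ attains a maximum larger than $s$ on the closure of the spatial projection of $\supp w$, which is a subset of $\overline\Omega$. This contradicts Corollary~\ref{cor_ucp} below.

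Apply the claim to $w=E_1^\pm f-E_2^\pm f$. For $f$ supported in $\R\times U_0$, it shows that $w=0$ on $\R\times U$. By transposition, $w=0$ on $\R\times U_0$ for $f$ supported in $\R\times U$. A second use of the claim shows that $U$ is matched. Proposition~\ref{prop_local} now contradicts $x_0\in\supp(m_1-m_2)$.
\end{proof}

\section{Energy estimates for conjugated elastic operators}

In this section we consider a single medium. For real $\xi$, let $G(x,\xi)$ be the largest eigenvalue of $\Gamma(x,\xi)/\rho(x)$. We write
$$\mathcal E(u)=\tfrac12\big(\rho|\p_tu|^2+c[\nabla u]:\nabla u\big)$$
for the energy density. The first estimate is our counterpart of \cite[Proposition 4.1]{Fei}.

\begin{proposition}\label{prop_energy}
Let $u=E^+f$. Let $\phi$ be Lipschitz, with $G(x,\nabla\phi)\leq1$ almost everywhere on an open subset of $\cO$ outside which $u(t,\cdot)$ vanishes for all $t\le T$. Then, for $\tau\geq0$ and $t\leq T$,
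$$\big\|e^{-\tau(t-\phi)}\rho^{1/2}\p_tu(t)\big\|_{L^2}\leq\int_{-\infty}^t\big\|e^{-\tau(s-\phi)}\rho^{-1/2}f(s)\big\|_{L^2}\,ds .$$
In particular, if $f$ vanishes for $t<\min(\phi(x),T)$, then so does $u$.
\end{proposition}

\begin{proof}
We have $\p_t\mathcal E-\dv(c[\nabla u]\p_tu)=f\cdot\p_tu$. The Cauchy--Schwarz inequality for the form defined by $c$ gives
$$\big|\p_tu\cdot c[\nabla u]\nabla\phi\big|\leq\big(c[\nabla u]:\nabla u\big)^{1/2}\big(\p_tu\cdot\Gamma(\nabla\phi)\p_tu\big)^{1/2}\leq\mathcal E .$$
Consequently,
$$\frac d{dt}\int e^{-2\tau(t-\phi)}\mathcal E\,dx\leq\int e^{-2\tau(t-\phi)}f\cdot\p_tu\,dx,$$
and the estimate follows by integration. For the last claim, let $\tau\to\infty$.
\end{proof}

Taking for $\phi$ a multiple of a Euclidean distance function, we see that waves travel with speed at most $v_*=\max_{|\xi|=1,\,x}G^{1/2}$. The time-reversed statements hold for $E^-$.

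Next we prove a Carleman estimate. Let $\Xi$ be the variable dual to $X\in\R^d$, and let $\tau\ge1$. Put $\langle\Xi\rangle=(|\Xi|^2+\tau^2)^{1/2}$ and $\|z\|_s=\|\langle D\rangle^sz\|_{L^2}$. We use pseudodifferential operators with large parameter $\tau$, see \cite[Chapter 2]{LLR}. A symbol of order $s$ satisfies $|\p_X^\alpha\p_\Xi^\beta a|\le C\langle\Xi\rangle^{s-|\beta|}$, and all principal symbols below are homogeneous in $(\Xi,\tau)$.

We need two standard facts. Fix $(\Xi_0,\tau_0)\neq0$ with $\tau_0\ge0$. Let $\chi$ be a Fourier multiplier, homogeneous of degree zero and supported in a sufficiently small conic neighborhood of $(\Xi_0,\tau_0)$. Let $z$ be supported sufficiently close to $X=0$.
\begin{itemize}
\item[(F1)] If $S$ has order two and its Hermitian principal symbol is positive definite at $(0,\Xi_0,\tau_0)$, then $\|\chi z\|_1^2\leq C\operatorname{Re}(S\chi z,\chi z)+C\|z\|_{1/2}^2$.
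\item[(F2)] If $S$ has order zero and its principal symbol is injective at $(0,\Xi_0,\tau_0)$, then $\|\chi z\|_0\leq C\|Sz\|_0+C\|z\|_{-1}$.
\end{itemize}

\begin{proposition}\label{prop_carleman}
Suppose that (H2) holds at $x=0$ and that $\psi(0)=0$. There are $M,\beta_0>0$ with the following property. Let $\varphi(t,x)$ be smooth and real, with the same gradient at the origin as $\psi+M\psi^2$, and with Hessian there within $\beta_0$ of that of $\psi+M\psi^2$. Then
$$\tau\|e^{\tau\varphi}w\|_1^2\leq C\|e^{\tau\varphi}Pw\|_0^2$$
for all large $\tau$ and all $w\in C_c^2$ supported in a sufficiently small neighborhood of $0\in\R^4$.
\end{proposition}

\begin{proof}
Let $X=(t,x)$ and $\Xi=(\omega,\xi)$. The principal symbol of $P_\tau=e^{\tau\varphi}Pe^{-\tau\varphi}$ is $\mathsf P=A+i\tau B$, with $A$ and $B$ real symmetric. At $X=0$ it depends only on $N=\nabla\psi(0)$, and $B=\Gamma'(\xi;N)$ there.

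Say that a point of the half-sphere $\{\langle\Xi\rangle=1,\ \tau\geq0\}$ is of \emph{type I} if, at $X=0$, the form $B$ is definite on $\ker\mathsf P$. We allow the kernel to be trivial. Equivalently, $\pm B+M'\mathsf P^*\mathsf P>0$ for one choice of sign and some $M'>0$. This is an open condition, so the remaining points form a compact set $\mathcal K$.

On $\mathcal K$ we have $\det\mathsf P=0$, and (H2) gives $b_\psi>0$ wherever $N\cdot\p_\xi p=0$. Define $p_1,p_2$ and $b_\varphi$ from $\det\mathsf P$ as in the introduction. The chain rule gives
\begin{equation}\label{bracket}
b_\varphi=\varphi''(\p_\Xi p,\overline{\p_\Xi p})+\tau^{-1}\operatorname{Im}\big(\overline{\p_\xi p}\cdot\p_xp\big),
\end{equation}
where the derivatives of $p$ are evaluated at $\Xi+i\tau\nabla\varphi$, and the formula extends continuously to $\tau=0$. Adding $M\psi^2$ to $\psi$ adds $2M|N\cdot\p_\xi p|^2$ to this expression at the origin. Thus $b_\varphi>0$ on $\mathcal K$ if $M$ is large and $\beta_0$ is small.

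Also, $p_1=p_2=0$ on $\mathcal K$. This is clear for $\tau>0$. For $\tau=0$ we have $p_2=\operatorname{tr}(B\adj\mathsf P)$. If this number is nonzero, then $\ker\mathsf P$ is a line on which $B\neq0$, so the point is of type I.

Let $z=e^{\tau\varphi}w$ and $y=\chi z$, with $\chi$ supported near a given point of the half-sphere. We claim that
\begin{equation}\label{micro}
\tau\|y\|_1^2\leq C\|P_\tau y\|_0^2+C\|z\|_1^2 .
\end{equation}

At a point of type I, let $\hat A,\hat B$ be the Weyl quantizations of $A,B$. They are symmetric, and $P_\tau-\hat A-i\tau\hat B$ has order one. Hence
$$\tau\operatorname{Re}(\hat By,\langle D\rangle y)=\operatorname{Im}(P_\tau y,\langle D\rangle y)+O(\|y\|_1^2).$$
By (F1),
$$C^{-1}\|y\|_1^2\leq\pm\operatorname{Re}(\hat By,\langle D\rangle y)+M'\|P_\tau y\|_{-1}^2+C\|z\|_{1/2}^2 .$$
Multiplying by $\tau$ and using $\tau\|z\|_{1/2}^2\le\|z\|_1^2$ proves \eqref{micro}.

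At a point of $\mathcal K$, compose $P_\tau$ on the left with the operator of order zero whose symbol is $\langle\Xi\rangle^{-4}\adj\mathsf P$. Modulo order one, the result is the scalar operator $Q_1+i\tau Q_2$, where $Q_l$ is the Weyl quantization of $\langle\Xi\rangle^{-4}p_l$. We have
$$\|(Q_1+i\tau Q_2)y\|_0^2\geq\tau\,(i[Q_1,Q_2]y,y).$$
At the given point, the principal symbol of $i[Q_1,Q_2]$ is $\langle\Xi\rangle^{-8}b_\varphi>0$. Thus (F1) proves \eqref{micro} again.

Finally, sum \eqref{micro} over a finite partition of unity. Since $[P_\tau,\chi]$ has order one, we obtain $\tau\|z\|_1^2\le C\|P_\tau z\|_0^2+C\|z\|_1^2$. The last term is absorbed for large $\tau$.
\end{proof}

For small $\beta>0$ we put
\begin{equation}\label{weight}
\varphi_0(x)=\psi(x)+M\psi(x)^2-\beta|x|^2 .
\end{equation}
Near the origin, $\varphi_0\leq-\beta|x|^2$ on $\{\psi\leq0\}$.

\begin{corollary}\label{cor_ucp}
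Suppose that (H2) holds at $x_0$, and let $V$ be a neighborhood of $x_0$. If $w$ is smooth on $\R\times V$, solves $Pw=0$ and vanishes where $\psi>\psi(x_0)$, then $w=0$ on $\R\times V'$ for some neighborhood $V'$ of $x_0$.
\end{corollary}

\begin{proof}
We may take $x_0=0$ and $\psi(0)=0$. Apply Proposition~\ref{prop_carleman} with $\varphi=\varphi_0-\beta t^2$ to a cutoff of $w$. The commutator with the cutoff is supported where $\varphi\leq-\epsilon$, for some $\epsilon>0$ independent of $w$. Letting $\tau\to\infty$ gives $w=0$ near the origin wherever $\varphi>-\epsilon$. Now translate in time.
\end{proof}

\section{Forward and backward waves with a common front}\label{sec_waves}

\subsection{Eikonal and transport equations}
Let $\mathbb B\Subset\cO$ be a ball. We call $\phi\in C^\infty(\overline{\mathbb B})$ a \emph{phase} for the medium $m$ if
$$G(x,\nabla\phi)=1$$
and the largest eigenvalue of $\Gamma(x,\nabla\phi)$ is simple on $\overline{\mathbb B}$. Let $e(x)$ be a smooth unit eigenvector for this eigenvalue. The \emph{rays} are the integral curves of $\frac12\p_\xi G(x,\nabla\phi)$. Along them, $\phi$ increases at unit rate. For a vector function $a(x)$ and a scalar function $F$,
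$$P\big(a\,F(t-\phi)\big)=\mathcal Qa\,F''+\mathcal Ta\,F'+\mathcal La\,F,$$
where
$$\mathcal Q=\rho I-\Gamma(\nabla\phi),\qquad \mathcal Ta=c[\nabla a]\nabla\phi+\dv c[a\otimes\nabla\phi],\qquad\mathcal La=-\dv c[\nabla a].$$
The exponential series $e^{\tau(t-\phi)}\sum\tau^{-k}a_k$ and the power series $\sum a_k(t-\phi)^k/k!$ therefore lead to the same equations,
\begin{equation}\label{transport}
\mathcal Qa_k+\mathcal Ta_{k-1}+\mathcal La_{k-2}=0\quad(k\geq1),\qquad a_0=a_{-1}=0 .
\end{equation}
The $k$th equation determines the component of $a_k$ orthogonal to $e$. The scalar product of the next equation with $e$ is a linear ordinary differential equation for $e\cdot a_k$ along the rays, because
$$e\cdot\mathcal T(\alpha e)=\rho\,\p_\xi G\cdot\nabla\alpha+(e\cdot\mathcal Te)\,\alpha .$$
Thus \eqref{transport} has a unique solution once the functions $e\cdot a_k$ are prescribed on a level surface of $\phi$.

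\subsection{Comparison of the two phases}
Let $U$ be matched, let $0<4\kappa<\delta$, and let $\phi_j$ be a phase for $m_j$, $j=1,2$. Suppose that $S\subset U\cap\mathbb B$ is a small open disc in a surface, or a flat disc, on which $\phi_1=\phi_2=-\delta$ and $\nabla\phi_1=\nabla\phi_2$. Choose the two eigenvectors equal on $S$. Given $\alpha\in C_c^\infty(S)$, let $Z_j$ be the union of the ray segments $|\phi_j|\le3\delta$ through $\supp\alpha$. We assume the following for $j=1,2$.
\begin{itemize}
\item[(W1)] These segments lie in $\mathbb B$, at distance greater than $4\delta v_*$ from $\p\mathbb B$. Here $v_*$ bounds the speeds of both media.
\item[(W2)] The part of $Z_j$ on which $\big||\phi_j|-\delta\big|\leq2\kappa$ lies in $U$.
\end{itemize}
Let $a_k^{(j)}$ solve \eqref{transport} for $m_j$ on $\{|\phi_j|<3\delta\}$. We prescribe $e\cdot a_1^{(j)}=\alpha$ and $e\cdot a_k^{(j)}=0$ for $k\geq2$ on $S$, and we take all amplitudes to vanish outside $Z_j$.

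\begin{proposition}\label{prop_waves}
There are $C^7$ solutions $v_j$ of $P_jv_j=0$ on $\{|t|<\delta-\kappa\}\times\cO$ such that $v_1=v_2$ for $x\in U$ and
\begin{equation}\label{taylor}
\p_t^kv_j(\phi_j(x),x)=a_k^{(j)}(x),\qquad k=0,1,2,
\end{equation}
wherever $|\phi_j(x)|<\delta-\kappa$. Moreover, suppose that $x\in U\cap\mathbb B$, $|\phi_1(x)|<\delta-\kappa$ and $a_1^{(1)}(x)\neq0$. Then $\phi_1(x)=\phi_2(x)$ and $a_k^{(1)}(x)=a_k^{(2)}(x)$ for all $k$.
\end{proposition}

\begin{proof}
Let $\vartheta\in C_c^\infty(-\kappa,\kappa)$ equal one on $[-\kappa/2,\kappa/2]$. For $K\geq10$ and $|t|\le2\delta$, set
$$V_j=\vartheta(t-\phi_j)\sum_{k=1}^Ka_k^{(j)}\frac{(t-\phi_j)^k}{k!},\qquad V_j^\pm=1_{\{\pm(t-\phi_j)>0\}}V_j .$$
By \eqref{transport}, $P_jV_j$ vanishes to order $K-1$ on the front $t=\phi_j$. Since $\mathcal Qa_1=0$, no delta function appears in $P_jV_j^\pm$. Hence
$$P_jV_j^\pm=1_{\{\pm(t-\phi_j)>0\}}P_jV_j\in H^{K-1}.$$

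Let $\chi_+(t)$ be smooth, equal to zero for $t\le-\delta-\kappa$ and to one for $t\geq-\delta+\kappa$. Put $\chi_-(t)=\chi_+(-t)$, and define
$$f_j^\pm=[P_j,\chi_\pm]V_j^\pm\in L^2,\qquad u_j^\pm=E_j^\pm f_j^\pm .$$
For $|t|<2\delta$ we then have
\begin{equation}\label{split}
u_j^\pm=\chi_\pm V_j^\pm+R_j^\pm,\qquad R_j^\pm=-E_j^\pm\big(\chi_\pm P_jV_j^\pm\big).
\end{equation}
By (W1), the remainders are supported over a compact subset of $\mathbb B$ during this time. By hyperbolic regularity they belong to $H^K\subset C^{K-3}$. By Proposition~\ref{prop_energy}, they vanish where $\pm(t-\phi_j)<0$.

The source $f_j^+$ is supported over $Z_j\cap\{|\phi_j+\delta|\le2\kappa\}$, which lies in $U$ by (W2). Along these parts of the rays, the phases and amplitudes of the two media solve the same equations with the same data. Hence $f_1^+=f_2^+$. Since $U$ is matched, $u_1^+=u_2^+$ on $\R\times U$.

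Fix $x\in U$ and let $J=(-\delta+\kappa,2\delta)$. By \eqref{split}, the function $u_j^+(\cdot,x)$ is $C^{K-3}$ on $J$, except possibly at $t=\phi_j(x)$. There its $k$th derivative jumps by $a_k^{(j)}(x)$, for $k\le K-3$. Suppose that, for one value of $j$, we have $\phi_j(x)\in J$ and some $a_k^{(j)}(x)\neq0$. The other wave must then have the same jumps at the same time. As $K$ is arbitrary, the two phases and all the amplitudes agree at $x$. This proves the last claim of the proposition.

By (W2), the same conclusion applies at every $x$ over which $f_1^-$ or $f_2^-$ is nonzero. Hence $f_1^-=f_2^-$, and $u_1^-=u_2^-$ on $\R\times U$. Now take $K=10$ and $v_j=u_j^++u_j^-$. For $|t|<\delta-\kappa$ both sources vanish, and
\begin{equation}\label{vform}
v_j=V_j+R_j^++R_j^-\in C^7 .
\end{equation}
Each remainder is $C^7$ and vanishes on one side of the front. This gives \eqref{taylor}.
\end{proof}

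\subsection{Equations for the differences}
We write
$$h=(\dot c,\dot\rho)=m_1-m_2,\quad\theta=\phi_1-\phi_2,\quad\dot a_k=a_k^{(1)}-a_k^{(2)},\quad w=v_1-v_2,$$
and $\dot\Gamma(\xi)=\dot c(\xi,\xi)$. Since the coefficients do not depend on time,
\begin{equation}\label{w_eq}
P_1\p_t^kw=(P_2-P_1)\p_t^kv_2 .
\end{equation}
On the set where $|\phi_1|,|\phi_2|<\delta-\kappa$, put $W_k(x)=\p_t^kw(\phi_1(x),x)$. By \eqref{taylor},
\begin{equation}\label{traces}
W_0=-\theta g_0,\qquad W_1=\dot a_1-\theta g_1,\qquad W_2=\dot a_2-\theta g_2,
\end{equation}
where $g_k(x)=\int_0^1\p_t^{k+1}v_2(\phi_2+s\theta,x)\,ds$.

Next, subtract the equations \eqref{transport} for the two media, first for $k=1$ and then for $k=2$. With $a=a_1^{(1)}$ and with $\mathbf e_l$ the standard basis vectors, we get
\begin{align}
\mathcal A(h,\theta)&:=\big(\dot\Gamma(\nabla\phi_1)-\dot\rho I+c_2(\nabla\theta,\nabla\phi_1)+c_2(\nabla\phi_2,\nabla\theta)\big)a=\mathcal Q_2\dot a_1,\label{A}\\
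\mathcal B(h,\theta)&:=(\p_l\dot c)(\mathbf e_l,\nabla\phi_1)a+(\p_l\p_n\theta)\,c_2(\mathbf e_l,\mathbf e_n)a\notag\\
&\phantom{:}=-\mathcal T_2\dot a_1-\mathcal Q_2\dot a_2+\mathcal C(h,\nabla\theta).\label{B}
\end{align}
Here $\mathcal C$ is a linear combination of the components of $h$ and $\nabla\theta$. Each of its coefficients contains a factor from $\nabla c_2$, $\nabla^2\phi_1$, $\nabla a$ or $a_2^{(1)}$. We regard $\mathcal A$ and $\mathcal B$ as linear differential operators in $(h,\theta)$ with given smooth coefficients.

\section{An algebraic lemma}

Fix a constant medium $(c,\rho)$ that satisfies (H1). Let $Y$ be a nonempty relatively open subset of $\{G(\xi)=1\}$ on which the largest eigenvalue of $\Gamma(\xi)$ is simple, with unit eigenvector $a(\xi)$. Freezing the coefficients of $\mathcal A,\mathcal B$ and replacing $\nabla$ by $\zeta$ leads to the equations
\begin{equation}\label{symbol}
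\big(\dot\Gamma(\xi)-\dot\rho I+\theta\,\Gamma'(\xi;\zeta)\big)a(\xi)=0,\qquad
\big(\dot c(\zeta,\xi)+\theta\,\Gamma(\zeta)\big)a(\xi)=0 .
\end{equation}
The unknowns are complex, and $\dot c$ has the symmetries of a stiffness tensor.

\begin{lemma}\label{lem_alg}
For each $\zeta\in\C^3\setminus0$ there are $\xi^1,\dots,\xi^L\in Y$ with the following property. If \eqref{symbol} holds with $(\xi,\theta)=(\xi^\ell,\theta^\ell)$ for every $\ell$, then $\dot c=0$, $\dot\rho=0$ and $\theta^1=\dots=\theta^L=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: continuation between the sheets.} Since $p$ is irreducible, its discriminant in $\omega$ is a nonzero polynomial. Thus $\Gamma(\xi)$ has three simple eigenvalues $\lambda_i$ for $\xi$ in an open dense subset of $\R^3$. Let $a_1,a_2,a_3$ be locally smooth real orthonormal eigenvectors there. On the sheet $\rho\omega^2=\lambda_i(\xi)$, the matrix $\adj(\Gamma(\xi)-\rho\omega^2I)$ is a nonzero multiple of $a_i\otimes a_i$.

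Suppose that a polynomial in $(\omega,\xi)$ vanishes on an open piece of one sheet. Its resultant with $p$ in $\omega$ then vanishes identically, so the polynomial is divisible by $p$. We obtain the following principle.
\begin{itemize}
\item[(P)] Consider a homogeneous quadratic relation for the eigenvector, with coefficients polynomial in $(\omega,\xi)$. If it holds on an open piece of one sheet, then it holds on all three sheets.
\end{itemize}

The matrix $\Gamma(\zeta)$ is nonzero. Indeed, $\bar\zeta\cdot\Gamma(\zeta)\bar\zeta=c[A]:A>0$ for $A=\operatorname{Re}(\bar\zeta\otimes\zeta)$. Apply (P) to $(q\cdot a_i)^2$, where $q$ is a nonzero row of $\Gamma(\zeta)$. Since the $a_i$ form a basis, it follows that $\Gamma(\zeta)a_i\neq0$ for all $i$ on an open dense set of $\xi$. After shrinking $Y$, we may assume that $\Gamma(\zeta)a(\xi)\neq0$ on $Y$.

For each $\xi\in Y$, the pairs $(\dot c,\dot\rho)$ for which \eqref{symbol} has a solution $\theta$ form a linear space. It suffices to show that the intersection of these spaces is zero. In that case finitely many of them already have zero intersection, and the second equation in \eqref{symbol} then gives $\theta^\ell=0$.

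\emph{Step 2: matrix identities.} Let $(\dot c,\dot\rho)$ belong to the intersection. Replace $\dot\rho$ by $\dot\rho\,\omega^2$ in \eqref{symbol}. The equations become homogeneous in $(\omega,\xi,\theta)$, so they are solvable on an open conic piece of the fastest sheet. Solvability means that two vectors in $\C^6$, both linear in the eigenvector, have vanishing $2\times2$ minors. By (P), the minors vanish on every sheet.

Hence, for $\xi$ in an open dense set, the equations have a solution $\theta_i(\xi)$ for each eigenvector $a_i$. With $\Theta=\sum_i\theta_i\,a_i\otimes a_i$ and $r=\dot\rho/\rho$, this reads
\begin{align}
\dot\Gamma(\xi)-r\Gamma(\xi)+\Gamma'(\xi;\zeta)\,\Theta(\xi)&=0,\label{I}\\
\dot c(\zeta,\xi)+\Gamma(\zeta)\,\Theta(\xi)&=0.\label{II}
\end{align}

\emph{Step 3: $\Theta$ is scalar on an open set.} By \eqref{I}, the matrix $\Gamma'(\xi;\zeta)\Theta$ is symmetric. With $n_{ik}=a_i\cdot\Gamma'(\xi;\zeta)a_k$, this means that $(\theta_i-\theta_k)n_{ik}=0$ for each pair $i,k$. If two of $n_{12},n_{13},n_{23}$ are nonzero at some $\xi$, then $\theta_1=\theta_2=\theta_3$ nearby, as required.

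Otherwise, there are an index $i$ and an open set on which $n_{ik}=0$ for both $k\neq i$. On this set,
$$\zeta\cdot\nabla_\xi a_i=\sum_{k\neq i}\frac{n_{ik}}{\lambda_i-\lambda_k}\,a_k=0 .$$
Since $a_i$ is real, $\eta\cdot\nabla_\xi a_i=0$ for some real $\eta\neq0$. Thus $a_i(\xi)\wedge\Gamma(\xi+s\eta)a_i(\xi)=0$ for small $s$. The coefficient of $s^2$ gives $a_i\wedge\Gamma(\eta)a_i=0$. By (P), this relation holds for all three eigenvectors. Therefore $\Gamma(\eta)$ commutes with $\Gamma(\xi)$ for every $\xi$.

By (H1), the real symmetric $3\times3$ matrix $\Gamma(\eta)$ is not scalar, so it has a simple eigenvalue. The corresponding unit eigenvector $e$ is an eigenvector of every $\Gamma(\xi)$. Then $e\cdot\Gamma(\xi)e-\rho\omega^2$ divides $p$, which contradicts (H1).

\emph{Step 4: conclusion.} We now have $\Theta=\theta(\xi)I$ on an open set. Since $\Gamma(\zeta)\neq0$, equation \eqref{II} shows that $\theta$ is a linear function of $\xi$. Thus \eqref{I} and \eqref{II} are polynomial identities, valid for all $\xi$.

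Multiply \eqref{I} on the left by $\zeta^T$ and \eqref{II} by $\xi^T$, and subtract. The symmetry of $c$ and $\dot c$ in their first two indices gives
$$\zeta^T\dot\Gamma(\xi)=\xi^T\dot c(\zeta,\xi),\qquad\zeta^Tc(\xi,\zeta)=\xi^T\Gamma(\zeta).$$
What remains is
$$\theta(\xi)\;c[\zeta\otimes\zeta]\,\xi=r\,\Gamma(\xi)\zeta .$$
A complex linear function on $\R^3$ vanishes at some $\xi\neq0$. Since $\Gamma(\xi)$ is invertible there, $r=0$. Next, $c[\zeta\otimes\zeta]\neq0$, because $c$ is invertible on symmetric matrices. Hence $\theta\equiv0$, and \eqref{I} gives $\dot\Gamma\equiv0$. This says that $\dot c_{ijkl}$ is antisymmetric in $j,l$. It is also symmetric in $i,j$, and a tensor with both properties vanishes.
\end{proof}

\section{Determination of $c$ and $\rho$ via the Carleman estimate}\label{sec_local}

\begin{proof}[Proof of Proposition~\ref{prop_local}]
We may take $x_0=0$ and $\psi(0)=0$. Put $N=\nabla\psi(0)$. Near the origin, the two media agree to infinite order on $\{\psi\ge0\}$. Symbols without a subscript refer to $m_1$.

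\emph{Step 1: a tangent ray of the fastest mode.} Choose a nonzero vector orthogonal to $N$, and let $\xi_0$ maximize the scalar product with this vector on the compact set $\{G(0,\xi)\leq1\}$. The form $\Gamma'(\xi_0;N)$ is not definite on the kernel of $\Gamma(\xi_0)-\rho I$. If it were, a small displacement along $N$ or $-N$ would give a maximizer in the interior of the set.

It follows that $p=N\cdot\p_\xi p=0$ at $(0,1,\xi_0)$, and that alternative (b) fails there. By (a), we have $H_p^2\psi=b_\psi>0$, where $H_p$ is the Hamilton vector field of $p$. In particular $H_p\neq0$, so the largest eigenvalue is simple at $\xi_0$. Near this point, $p$ is a nonzero multiple of $G-\omega^2$. Therefore the ray $\gamma$ through $(0,\xi_0)$ satisfies
\begin{equation}\label{ray}
\psi(\gamma(s))>0\qquad\text{for small }s\neq0 .
\end{equation}
In particular, $\gamma$ is a ray for both media.

\emph{Step 2: the waves.} For $\xi$ near $\xi_0$ with $G(0,\xi)=1$, the method of characteristics gives a phase $\phi_1$ for $m_1$ with $\phi_1(0)=0$ and $\nabla\phi_1(0)=\xi$, depending smoothly on $\xi$. For small $\delta$, let $\phi_2$ be the phase for $m_2$ that equals $-\delta$ on $\{\phi_1=-\delta\}$ and increases in the same direction. By smooth dependence on parameters, both phases exist on a ball $\mathbb B$ about the origin that does not depend on $\delta$ or $\xi$.

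Fix $\delta$ so small that \eqref{ray} holds for $0<|s|\le3\delta$ and that (W1) holds for thin tubes around $\gamma$. Put $\kappa=\delta/5$. Let $\alpha$ be the restriction to $\{\phi_1=-\delta\}$ of a bump function with small support that equals one near $\gamma(-\delta)$. For $\xi=\xi_0$, condition (W2) holds by \eqref{ray}, and $a_1^{(1)}(0)\neq0$. These properties persist for $\xi$ in a relative neighborhood $Y$ of $\xi_0$.

Thus Proposition~\ref{prop_waves} applies for each $\xi\in Y$. Near the origin, the functions $h$, $\theta$, $\dot a_k$ and $w$ vanish where $\psi>0$. In particular, $\nabla\phi_2(0)=\xi$ and $g_0(0)=a_1^{(1)}(0)\neq0$. At $x=0$, the principal symbols of $\mathcal A$ and $\mathcal B$ are the left sides of \eqref{symbol}, up to a nonzero factor.

For each point $(\eta,\tau)$ of the half-sphere $\{|\eta|^2+\tau^2=1,\ \tau\geq0\}$, apply Lemma~\ref{lem_alg} with $\zeta=i\eta-\tau N$. The resulting finite set of covectors also works for nearby points. By compactness, finitely many $\xi^\ell\in Y$ suffice altogether. We mark the corresponding waves by the superscript $\ell$.

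Let $\varphi_0$ be as in \eqref{weight}, with $\beta$ so small that Proposition~\ref{prop_carleman} applies to all the weights
$$\varphi^\ell(t,x)=\varphi_0(x)-\beta\big(t-\phi_1^\ell(x)\big)^2 .$$
Let $\chi_0(x)$ and $\chi_1(s)$ be cutoffs with small support that equal one near zero. For a function $F$ of $x$, write
$$[F]_s=\|e^{\tau\varphi_0}\chi_0F\|_s .$$
Every term below in which a cutoff is differentiated is supported where $\psi\le0$ and the weight is bounded above by a negative constant. All such terms are $O(e^{-\epsilon\tau})$ for a fixed $\epsilon>0$.

\emph{Step 3: an upper bound on the front.} Fix $\ell$ and omit it from the notation. For $0\le k\le3$, put
$$z_k=e^{\tau\varphi}\chi_0(x)\,\chi_1(t-\phi_1)\,\p_t^kw .$$
The right side of \eqref{w_eq} is bounded by $C(|h|+|\nabla h|)$. Also, $\int e^{-2\tau\beta s^2}ds=C\tau^{-1/2}$. Proposition~\ref{prop_carleman} therefore gives
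$$\tau\|z_k\|_1^2\leq C\tau^{-1/2}[h]_1^2+Ce^{-2\epsilon\tau}.$$

Use $(s,x)$ as coordinates, where $s=t-\phi_1(x)$. This changes the norms by bounded factors. At $s=0$ we have $z_k=e^{\tau\varphi_0}\chi_0W_k$. Moreover, $\p_sz_k=z_{k+1}-2\beta\tau s\,z_k$ up to a cutoff term. Integrating the $s$-derivative of the squared spatial norm $\|z_k(s,\cdot)\|_1^2$ gives, for $k\le2$,
$$[W_k]_1^2\leq C\big(\tau\|z_k\|_1^2+\|z_{k+1}\|_1^2\big)+Ce^{-2\epsilon\tau}\leq C\tau^{-1/2}[h]_1^2+Ce^{-2\epsilon\tau}.$$
Since $g_0\neq0$ near the origin, \eqref{traces} expresses $\theta$, $\dot a_1$ and $\dot a_2$ as linear combinations of $W_0,W_1,W_2$ with $C^1$ coefficients. Hence, for every $\ell$,
\begin{equation}\label{upper}
[\theta^\ell]_1+[\dot a_1^\ell]_1+[\dot a_2^\ell]_1\leq C\tau^{-1/4}[h]_1+Ce^{-\epsilon\tau}.
\end{equation}

\emph{Step 4: a lower bound.} Conjugate $\mathcal A^\ell$ and $\mathcal B^\ell$ by $e^{\tau\varphi_0}$, and compose the first with $\langle D\rangle$ on the left. The resulting operators act as operators of order zero on the functions
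$$\langle D\rangle(e^{\tau\varphi_0}\chi_0h),\qquad\langle D\rangle^2(e^{\tau\varphi_0}\chi_0\theta^\ell).$$
At $x=0$ and on the half-sphere, their principal symbols are given by \eqref{symbol} with $\zeta=i\eta-\tau N$. At each point of the half-sphere, some subfamily of the indices $\ell$ gives an injective symbol, by our choice of the $\xi^\ell$. Applying (F2) and a partition of unity, we obtain
$$[h]_1\leq C\sum_\ell\Big([\mathcal A^\ell(h,\theta^\ell)]_1+[\mathcal B^\ell(h,\theta^\ell)]_0+[\theta^\ell]_1\Big)+C[h]_0+Ce^{-\epsilon\tau}.$$
By \eqref{A} and \eqref{B}, it follows that
$$[h]_1\leq C\sum_\ell\big([\theta^\ell]_1+[\dot a_1^\ell]_1+[\dot a_2^\ell]_0\big)+C[h]_0+Ce^{-\epsilon\tau}.$$
Insert \eqref{upper} and use $[h]_0\leq\tau^{-1}[h]_1$. For large $\tau$ this gives $[h]_1\leq Ce^{-\epsilon\tau}$. Hence $\chi_0h=0$ on $\{\varphi_0>-\epsilon\}$, which is a neighborhood of the origin.
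\end{proof}

\section{Media close to a homogeneous one}

\subsection{Uniqueness without convexity}
Near a constant medium we can replace the Carleman estimate by the classical multiplier estimate, cf.\ \cite{AK}. We include its short proof.

\begin{lemma}\label{lem_obs}
Let $m$ be sufficiently close to the constant medium $m_0$ in $C^1$, and let $T$ be sufficiently large, depending only on $m_0$ and $\Omega$. Every $w\in C^2([-T,T]\times\R^3)$ that vanishes for $x\notin\overline\Omega$ satisfies $\|w\|_{H^1}\leq C_T\|Pw\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $H(t)=\int\mathcal E(w)\,dx$. By the inequalities of Korn and Poincar\'e, $H(t)$ controls the squared $L^2$ norms of $w$, $\nabla w$ and $\p_tw$ at time $t$. With $w'=x\cdot\nabla w+w$, integration by parts gives
\begin{multline*}
\iint Pw\cdot w'=\Big[\int\rho\,\p_tw\cdot w'\,dx\Big]_{-T}^T+\int H\,dt\\
+\frac12\iint\Big((x\cdot\nabla\rho)|\p_tw|^2-(x\cdot\nabla c)[\nabla w]:\nabla w\Big).
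\end{multline*}
The last term can be absorbed, so $\int H\,dt\leq C\sup H+C\|Pw\|_{L^2}^2$. The energy identity gives $\sup H\leq T^{-1}\int H\,dt+CT\|Pw\|_{L^2}^2$. The claim follows for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_hom}]
Extend $m_1$ to $\R^3$ so that it remains $O(\varepsilon)$-close to $m_0$ in $C^{k_0}$, and put $m_2=m_1$ outside $\Omega$. For any large ball $\cO$, the set $U=\cO\setminus\overline\Omega$ is matched by Lemma~\ref{lem_glue}. Below, $o(1)$ refers to the limit $\varepsilon\to0$ with $k_0$ fixed and large.

Apply Lemma~\ref{lem_alg} to $m_0$, with $\zeta=i\eta$ and $\eta$ a real unit vector. Since $\Gamma(\zeta)$ is now invertible, adding further covectors preserves the conclusion of the lemma. By compactness, one finite family $\xi^\ell$ works for all $\eta$. Let $\mathcal A_0^\ell,\mathcal B_0^\ell$ be the constant coefficient operators with symbols \eqref{symbol}. The theorems of Plancherel and Poincar\'e give, for functions supported in $\overline\Omega$,
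\begin{equation}\label{plancherel}
\|h\|_{H^1}+\sum_\ell\|\theta^\ell\|_{H^2}\leq C\sum_\ell\Big(\|\mathcal A^\ell_0(h,\theta^\ell)\|_{H^1}+\|\mathcal B^\ell_0(h,\theta^\ell)\|_{L^2}\Big).
\end{equation}

Fix one of the covectors $\xi=\xi^\ell$, with eigenvector $a=a(\xi)$. Let $\Omega'$ be a ball containing $\overline\Omega$. Take $T$ as in Lemma~\ref{lem_obs} and so large that $|x\cdot\xi|<T/2$ on $\Omega'$. Put $\kappa=4T$ and $\delta=20T$. Let $S$ be a disc in the plane $x\cdot\xi=-\delta$. Choose $S$ and $\alpha$ so that $\alpha=1$ on all rays of the phase $x\cdot\xi$ for $m_0$ that pass within distance $5\delta v_*$ of $\Omega'$. Then choose $\mathbb B$ and $\cO$ large enough for (W1).

For small $\varepsilon$, there are phases $\phi_j$ on $\mathbb B$, close to $x\cdot\xi$, that equal $-\delta$ on the plane. Conditions (W1) and (W2) hold, so Proposition~\ref{prop_waves} applies.

Consider the same construction for $m_0$. Where $\alpha=1$, it gives $a_1=a$ and $a_k=0$ for $k\geq2$, and $V^\pm$ are exact plane waves there. By finite speed of propagation, the remainders vanish on $\Omega'$. Thus \eqref{vform} equals $(t-x\cdot\xi)a$ on $[-T,T]\times\Omega'$.

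As $\varepsilon\to0$, the phases and the first ten amplitudes for $m_j$ converge to those for $m_0$ in $C^{12}$, provided that $k_0$ is large. The remainders in \eqref{split} stay bounded in $H^{10}$ and converge in $L^2$, so they converge in $C^4$. Consequently,
\begin{equation}\label{close}
v_j=(t-x\cdot\xi)a+o(1)\qquad\text{in }C^4([-T,T]\times\Omega').
\end{equation}
By Proposition~\ref{prop_waves}, the functions $w$, $\theta$ and $\dot a_k$ vanish on $\Omega'\setminus\overline\Omega$. We extend them from $\Omega'$ by zero.

For $k=1,2$, the right side of \eqref{w_eq} contains only derivatives of $v_2$ of orders two to four. By \eqref{close}, it is $o(1)(|h|+|\nabla h|)$. Apply Lemma~\ref{lem_obs} to $\p_tw$ and $\p_t^2w$, and then take traces on $t=\phi_1(x)$. This gives
$$\|W_1\|_{H^1}+\|W_2\|_{L^2}\leq o(1)\|h\|_{H^1}.$$
By \eqref{close}, the functions $g_1,g_2$ are $o(1)$ in $C^1$. So \eqref{traces} yields
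$$\|\dot a_1\|_{H^1}+\|\dot a_2\|_{L^2}\leq o(1)\big(\|h\|_{H^1}+\|\theta\|_{H^1}\big).$$
Finally, the coefficients of $\mathcal C$, $\mathcal A-\mathcal A_0$ and $\mathcal B-\mathcal B_0$ are $o(1)$ in $C^1(\Omega')$. By \eqref{A} and \eqref{B}, the right side of \eqref{plancherel} is therefore $o(1)$ times its left side. Hence $h=0$ for small $\varepsilon$.
\end{proof}

\subsection{Media that satisfy Hypothesis~\ref{hypo}}
The generic irreducibility in part (i) below was proved in \cite{dHILV}. We give a direct argument that also describes the singular points.

\begin{proposition}\label{prop_ex}
Fix $\rho>0$ in (i) and (ii).
\begin{itemize}
\item[(i)] For $c$ outside a proper algebraic subset of $\R^{21}$, the surface $\{p=0\}\subset\C P^3$ has finitely many singular points, and (H1) holds.
\item[(ii)] Every tensor as in (i) that is sufficiently close to a given isotropic tensor has an admissible direction.
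\item[(iii)] For any medium, if $\nabla\psi(x)$ is admissible at $x$ and the Hessian $\psi''(x)$ is sufficiently positive, then (H2) holds at $x$.
\item[(iv)] Let $m_0$ be as in Corollary~\ref{cor}. There is a function $\psi$, positive on $\overline\Omega$, such that Hypothesis~\ref{hypo} holds on $\overline\Omega$ for all media in a $C^1$ neighborhood of $m_0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Allow $c$ to be complex. For $\xi\neq0$, the linear map $c\mapsto\Gamma(\xi)$ is onto the symmetric matrices, as one sees after a linear change of coordinates taking $\xi$ to $\mathbf e_1$. Points with $\xi=0$ do not lie on the surface. The symmetric matrices of rank $2$, $1$ and $0$ form manifolds of codimension $1$, $3$ and $6$.

By the parametric transversality theorem, the map $(\omega,\xi)\mapsto\Gamma(\xi)-\rho\omega^2I$ on $\C^4\setminus0$ is transversal to all three for almost every $c$. The exceptional set is constructible, so it lies in a proper algebraic set. For the other tensors, the points of rank two are smooth points of the surface, the points of rank one are finite in number in $\C P^3$, and rank zero does not occur. A factorization of $p$ would produce a curve of singular points. Thus (H1) holds.

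(ii) If $p=0$ and $\p_\xi p=0$, then $\p_\omega p=0$ as well. This follows from Euler's identity when $\omega\ne0$, and from the evenness of $p$ in $\omega$ when $\omega=0$. So admissibility concerns only the singular points. By B\'ezout's theorem, their number is bounded by an absolute constant.

A non-real singular point has a representative $(\omega,\xi+i\tau N)$ only if $(0,N)$ lies in the plane spanned by its real and imaginary parts. This excludes a null set of directions $N$. A real singular point has $\omega\neq0$, so such a representative must have $\tau=0$. Near an isotropic tensor, its kernel is the two-dimensional eigenspace of the shear waves.

For an isotropic tensor with shear modulus $\mu$, this eigenspace is $\xi^\perp$, and the form $\Gamma'(\xi;N)$ restricts to $2\mu(N\cdot\xi)I$ on it. For a tensor at distance $\epsilon$ from it, and for unit vectors $N$ and $\xi$, alternative (b) therefore holds if $|N\cdot\xi|>C\epsilon$. The excluded bands have total area $O(\epsilon)$, so they do not cover the sphere.

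(iii) Admissibility says that $\p_\xi p\neq0$ on the compact set $\mathcal K$ from the proof of Proposition~\ref{prop_carleman}. By \eqref{bracket}, we have $b_\psi>0$ on $\mathcal K$ when $\psi''$ is sufficiently positive. A point of type I with $p=0$ satisfies (b). Indeed, if $\tau>0$ and $\mathsf Pa=0$, then $\bar a\cdot Ba=0$, so such a point must have $\tau=0$.

(iv) By the last observation, (H2) says that $N\ne0$ and that every point of the half-sphere satisfies one of three open conditions: it is of type I, or $N\cdot\p_\xi p\neq0$, or $b_\psi>0$. Thus (H2) on a compact set is stable under $C^1$ perturbations of the medium. In the same way, the admissible directions form an open set. Condition (H1) is also open, since the reducible forms of degree six form a closed set.

Let $N$ be admissible for $m_0$, and put $\psi=C_0+N\cdot x+\epsilon|x|^2$. For small $\epsilon>0$, the vector $\nabla\psi(x)$ is admissible for every $x\in\overline\Omega$. For $m_0$, formula \eqref{bracket} gives $b_\psi=2\epsilon|\p_\xi p|^2$. Hence Hypothesis~\ref{hypo} holds on $\overline\Omega$ for $m_0$, and therefore for nearby media. It remains to take $C_0$ large.
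\end{proof}

\end{document}
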